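\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\TT}{(\mathrm{TT})}
\newcommand{\TTT}{(\mathrm{TT})/\mathrm{T}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}
\title[Property (TT) and hyperbolic superrigidity]{Property $\TT$ and hyperbolic superrigidity for universal lattices}
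\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
No finite index subgroup of a universal lattice $\SL_n(\Z[x_1,\ldots,x_k])$, $n\geq 3$, acts on a Gromov hyperbolic space with a loxodromic element, and all these groups have property $\TT$ of Monod. The same holds for elementary Chevalley groups of rank at least $2$ over finitely generated commutative rings, in every type except the symplectic one. This removes the acylindricity hypothesis and the restriction ``modulo $\mathrm{T}$'' from Mimura's superrigidity theorems. The key is that the powers of any element have sublinear length in elementary generators. Both hypotheses are needed: symplectic universal lattices and noncommutative universal lattices carry infinite dimensional spaces of homogeneous quasi-homomorphisms.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}
Throughout, groups are discrete, and rings are unital and, unless we say otherwise, commutative. The letter $\Phi$ stands for a reduced irreducible root system of rank at least $2$. Exceptional types are allowed, and $B_2=C_2$ counts as type $C$. We write $\E(\Phi,R)$ for the simply connected elementary Chevalley group over a ring $R$, and $\E_n(R)$ for $\E(A_{n-1},R)$. A \textit{hyperbolic space} is a geodesic Gromov hyperbolic space, not necessarily proper, and actions on it are isometric. The space of homogeneous quasi-homomorphisms $\Gamma\to\R$ is denoted by $Q(\Gamma)$.

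Our subject is \textit{superrigidity with negatively curved targets}. By theorems of Farb--Kaimanovich--Masur \cite{KaMa,FaMa} and Bridson--Wade \cite{BrWa}, a higher rank lattice has only finite images in mapping class groups $\mathrm{MCG}(\Sigma)$ and in $\mathrm{Out}(F_N)$. M. Mimura \cite{Mim11} extended this to the \textit{universal lattices} $\SL_n(\Z[x_1,\ldots,x_k])$, $n\geq3$, and to the \textit{symplectic universal lattices} $\Sp_{2n}(\Z[x_1,\ldots,x_k])$, $n\geq 2$. These groups coincide with their elementary subgroups \cite{Sus,GMV}. The strongest form of his result known to us is the following; see Section~\ref{sec:prem} for the terminology.

\begin{thm}[\cite{Mim11}; {\cite[Theorems 1.1 and 4.1]{Mim18}}]\label{thm:mim}
Let $R$ be finitely generated, and let $\Gamma$ have finite index in $\E(\Phi,R)$.
\begin{enumerate}[$(i)$]
\item The group $\Gamma$ has property $\TTT$.
\item If $\Gamma$ maps to a group acting acylindrically and non-elementarily on a hyperbolic space, then $\Gamma$ has bounded orbits in that space.
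\item Every homomorphism from $\Gamma$ to $\mathrm{MCG}(\Sigma)$ or to $\mathrm{Out}(F_N)$ has finite image.
\end{enumerate}
\end{thm}

Two restrictions appear here: the trivial representation is excluded in $(i)$, and acylindricity is assumed in $(ii)$. For lattices in simple groups of higher rank neither is needed, by Burger--Monod \cite{BuMo} and Haettel \cite{Hae}. Manning \cite{Man} had earlier treated actions of Chevalley groups over rings of integers. Whether universal and symplectic universal lattices have the full property $\TT$ is asked at the end of \cite[Subsection 2.2]{Mim11}. Our main result removes both restrictions.

\begin{mthm}\label{mthm:A}
Let $R$ be any commutative ring, and let $\Gamma$ have finite index in $\E(\Phi,R)$.
\begin{enumerate}[$(i)$]
\item No action of $\Gamma$ on a hyperbolic space is of general type.
\item Suppose that $\Phi$ is not of type $C$. Then no action of $\Gamma$ on a hyperbolic space has a loxodromic element, and $Q(\Gamma)=0$. If $R$ is finitely generated, then $\Gamma$ has property $\TT$.
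\end{enumerate}
In particular, $(ii)$ applies to $\SL_n(\Z[x_1,\ldots,x_k])$ for all $n\geq3$ and all $k$.
\end{mthm}

In the language of \cite{BFG}, the groups in $(ii)$ have hereditary property $(\mathrm{NL})$. Bounded orbits cannot be expected in this generality, since every countably infinite group has a horocyclic action. For acylindrical actions, Theorem~\ref{mthm:A} gives back item $(ii)$ of Theorem~\ref{thm:mim}, by Osin's trichotomy \cite{Osi} and property $(\mathrm{T})$ \cite{EJK}. It also applies to actions that are not acylindrical, such as those of surface homeomorphism groups on fine curve graphs \cite{BHW}. In terms of homomorphisms it reads as follows.

\begin{cor}\label{cor:hom}
Let $\Gamma$ be as in Theorem~$\ref{mthm:A}$ $(ii)$. Let $\Lambda$ be a group with a finite index subgroup $\Lambda_0$, each of whose nontrivial elements is loxodromic for some action of $\Lambda_0$ on some hyperbolic space. Then every homomorphism $\Gamma\to\Lambda$ has finite image.
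\end{cor}

The hypotheses on $\Phi$ and on $R$ in item $(ii)$ cannot be dropped.

\begin{mthm}\label{mthm:B}
Let $\Gamma$ have finite index either in $\Sp_{2n}(\Z[x_1,\ldots,x_k])$, where $n\geq2$ and $k\geq1$, or in the noncommutative universal lattice $\E_n(\Z\langle x_1,\ldots,x_k\rangle)$, where $n\geq3$ and $k\geq2$. Then $Q(\Gamma)$ is infinite dimensional. Hence $\Gamma$ fails to have $\TT$, and it acts on a quasi-line with a loxodromic element.
\end{mthm}

Thus, for $k\geq1$, \textit{the group $\E(\Phi,\Z[x_1,\ldots,x_k])$ has $\TT$ if and only if $\Phi$ is not of type $C$}. This answers the question of \cite{Mim11} for both families.

The main difficulty in Theorem~\ref{mthm:A} is to show that $Q(\Gamma)=0$. Over rings of integers this follows from bounded generation by root elements, which is what \cite{Man} uses. To our knowledge bounded generation is open for $\SL_n(\Z[x])$, and it is false for $\SL_3(\mathbb{C}[x])$ \cite{vdK82}. We prove a substitute which holds over every ring. Let $|g|_R$ be the word length of $g$ with respect to the set of \textit{all} root elements $x_\alpha(r)$, $r\in R$.

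\begin{thm}\label{thm:sub}
Suppose that $\Phi$ is not of type $C$. For every commutative ring $R$ and every $g\in\E(\Phi,R)$,
$$\lim_{m\to\infty}\frac{|g^m|_R}{m}=0 .$$
\end{thm}

The vanishing of $Q(\SL_n(R))$ was proved in \cite{Mim10} for Euclidean $R$ and $n\geq6$. This answered, in that range, a question of Ab\'ert and Monod \cite[Problem Q]{Mon06} on polynomial rings over a field. Theorem~\ref{mthm:A} covers all $n\geq 3$. By Bavard duality (see \cite{Cal}), it also shows that the stable commutator length of $\Gamma$ vanishes. We have one further consequence.

\begin{cor}\label{cor:H2}
For $n\geq5$ and every commutative ring $R$, $H^2_{\mathrm b}(\E_n(R);\R)=0$.
\end{cor}

The proof of Theorem~\ref{thm:sub} follows the plan of Suslin's proof \cite{Sus} that $\SL_n=\E_n$ over polynomial rings: Mennicke symbols, induction on the degree of a monic polynomial, and Quillen patching \cite{Qui}. Each step of the induction costs a bounded number of root elements, but the number of steps is unbounded. The new point is that the Mennicke symbol can be \textit{homogenized}, after which these steps cost nothing. Counting root elements in Mennicke's identities goes back to \cite{CaKe,vdK82}, and counting them in localization arguments goes back to Sivatski, Stepanov and Vavilov (see \cite{Ste}). Our reduction to $\SL_2$ is in the spirit of Vaserstein's \cite{Vas}, which we do not use. From Theorem~\ref{thm:mim} we use item $(i)$.

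\bigskip
\textbf{Organization of this paper}: Section~\ref{sec:prem} collects preliminaries. Section~\ref{sec:men} introduces the homogenized Mennicke symbol. In Section~\ref{sec:red} we reduce certain elements over $A[t]$, with $A$ semilocal, to $\SL_2$. Section~\ref{sec:patch} patches the local estimates and proves Theorem~\ref{thm:sub}. Theorem~\ref{mthm:A} and its corollaries are proved in Section~\ref{sec:hyp}, and Theorem~\ref{mthm:B} in Section~\ref{sec:sharp}.

\section{Preliminaries}\label{sec:prem}
\subsection{Quasi-homomorphisms and property $\TT$}
A \textit{quasi-cocycle} into a unitary representation $\pi$ of $\Gamma$ is a map $b$ whose \textit{defect} $\sup_{g,h}\|b(gh)-b(g)-\pi(g)b(h)\|$ is finite. The group $\Gamma$ has \textit{property} $\TT$ if all quasi-cocycles are bounded \cite{Mon01}. It has \textit{property} $\TTT$ if this holds whenever $\pi\not\supseteq1_\Gamma$. Property $\TT$ passes to finite index subgroups, by induction of quasi-cocycles.

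A \textit{quasi-homomorphism} is a quasi-cocycle into the trivial module $\R$. If $f$ has defect $D$, then its homogenization $\lim_m f(g^m)/m$ lies in $Q(\Gamma)$ and differs from $f$ by at most $D$. Elements of $Q(\Gamma)$ are invariant under conjugation and additive on commuting pairs. They are determined by their restrictions to any finite index subgroup. See \cite[Chapter 2]{Cal}.

\subsection{Actions on hyperbolic spaces}
An action is \textit{elliptic}, \textit{horocyclic} or \textit{lineal} if its limit set has $0$, $1$ or $2$ points, respectively. Elliptic means that orbits are bounded. In the remaining cases the action is \textit{focal} if it fixes a boundary point, and of \textit{general type} if not. We use the following standard facts; see \cite[Section 3]{CCMT} and \cite[Section 2]{BFG}.
\begin{enumerate}[(H1)]
\item An action is of general type if and only if there are two loxodromic elements with no common endpoint. Such an action has no finite orbit on the boundary.
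\item If an action fixes a boundary point, then the Busemann quasi-homomorphism is a homogeneous quasi-homomorphism which is nonzero exactly on the loxodromic elements.
\item If $Q(\Gamma)\neq0$, then $\Gamma$ acts on a quasi-line with a loxodromic element \cite[Lemma 4.15]{ABO}.
\item If a nilpotent group has unbounded orbits, then its limit set has one or two points. Every subgroup with unbounded orbits has the same limit set.
\end{enumerate}
For (H4), recall that focal and general type actions produce free subsemigroups of rank two. In the lineal case an orbit is a quasi-line, so an unbounded subgroup contains a loxodromic element.

\subsection{Chevalley groups and word lengths}
Let $G$ be the simply connected Chevalley--Demazure group scheme of type $\Phi$, and abbreviate $\E(\Phi,R)$ to $\E(R)$. For linearly independent roots $\gamma,\varepsilon$ we have
\begin{equation}\label{eq:comm}
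[x_\gamma(a),x_\varepsilon(b)]=\prod_{i,j\geq1}x_{i\gamma+j\varepsilon}(N_{ij}a^ib^j),\qquad N_{ij}\in\Z .
\end{equation}

We need the following uniform version of the dilation lemma; compare \cite{Ste}.

\begin{lem}\label{lem:dil}
There is $L=L(\Phi)$ with the following property. Let $\mathbf g\in G(\Z[G])$ be the generic element and let $\alpha\in\Phi$. Then there is an identity
$$\mathbf g\,x_\alpha(y^3z)\,\mathbf g^{-1}=\prod_{l=1}^Lx_{\beta_l}(y\,p_l),\qquad \beta_l\in\Phi,\quad p_l\in\Z[G][y,z].$$
\end{lem}
\begin{proof}
We use two known results, both stated in \cite{Ste}. First, $\E(R)$ is normal in $G(R)$ (Taddei \cite{Tad}). Second, for $y\in R$ the normal closure in $\E(R)$ of all $x_\beta(y^3r)$ lies in the subgroup generated by all $x_\beta(yr)$ (Tits, Vaserstein).

By the first, $\mathbf gx_\alpha(w)\mathbf g^{-1}\in\E(\Z[G][w])$. This element is trivial at $w=0$. Splitting each parameter into its constant term and a multiple of $w$, we see that it lies in the normal closure of the elements $x_\beta(wr)$. Substitute $w=y^3z$ and apply the second result.
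\end{proof}

For $g\in G(R)$, let $\|g\|=\|g\|_R$ be the least number of $G(R)$-conjugates of root elements with product $g$. Both $\|g\|$ and $|g|$ are set to be $\infty$ outside $\E(R)$. Lemma~\ref{lem:dil} with $y=1$ gives
\begin{equation}\label{eq:norms}
\|g\|\leq|g|\leq L\|g\|.
\end{equation}
The distance $\dist(g,h)=\|g^{-1}h\|\in[0,\infty]$ is invariant under multiplication on both sides. In particular $\dist(g^m,h^m)\leq m\dist(g,h)$. Hence the \textit{stable norm}
$$\tau_R(g)=\inf_{m\geq 1}\|g^m\|/m$$
satisfies
\begin{equation}\label{eq:tau}
\tau_R(g)\leq\tau_R(h)+\dist(g,h).
\end{equation}

\section{Homogenized Mennicke symbols}\label{sec:men}
In this section $\Phi$ is not of type $C$. Fix a long simple root $\alpha_0$. It lies in a subsystem of type $A_2$ consisting of long roots; this is where type $C$ is excluded. We get a homomorphism $\SL_3\to G$ that sends elementary matrices to root elements, and whose restriction to the upper left $\SL_2$ is the root homomorphism of $\alpha_0$. We measure norms and distances of matrices through their images in $G(R)$.

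For each unimodular pair $(a,b)$ in $R$, choose $M(a,b)\in\SL_2(R)$ with first row $(a,b)$. Two choices differ by one elementary matrix. The next lemma is Mennicke's calculus (see \cite{BMS}), with the number of operations recorded.

\begin{lem}\label{lem:men}
There is an absolute constant $c$ such that, writing $g\approx h$ for $\dist(g,h)\leq c$, we have:
\begin{enumerate}[$(1)$]
\item $M(a+rb,b)\approx M(a,b)$ for $r\in R$, and $M(u,b)\approx1$ for $u\in R^\times$;
\item $M(a,b)\approx M(b,a)$;
\item $M(aa',b)\approx M(a,b)M(a',b)$.
\end{enumerate}
\end{lem}
\begin{proof}
Item $(1)$ follows by column operations. For $(2)$, multiplication on the right by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ turns the first row into $(b,-a)$. Conjugation by $\diag(1,-1,-1)\in\E_3(\Z)$ then turns it into $(b,a)$.

For $(3)$, let $(p,q)$ and $(p',q')$ be the second rows of $M(a,b)$ and $M(a',b)$. After conjugating $M(a',b)$ by a signed permutation matrix, the product becomes
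$$\begin{pmatrix}a&b&0\\p&q&0\\0&0&1\end{pmatrix}\begin{pmatrix}a'&0&b\\0&1&0\\p'&0&q'\end{pmatrix}=\begin{pmatrix}aa'&b&ab\\pa'&q&pb\\p'&0&q'\end{pmatrix}.$$
Subtract $a$ times the second column from the third. Add $q'$ times the second row to the third. Then clear the second row using its last entry, which is $-1$. The result is
$$\begin{pmatrix}aa'&b&0\\0&0&-1\\p'+pa'q'&qq'&0\end{pmatrix}.$$
A signed permutation of the last two rows gives a matrix in $\SL_2(R)$ with first row $(aa',b)$.
\end{proof}

By $(3)$, the sequence $\|M(a^m,b)\|+c\in[0,\infty]$ is subadditive in $m$. Its quotient by $m$ is therefore non-increasing when the positive integers are \textit{directed by divisibility}. So the following limit along that directed set exists.

\begin{defn}
The \textit{homogenized Mennicke symbol} of a unimodular pair is
$$\sigma(a,b)=\lim_m\frac{\|M(a^m,b)\|}{m}\in[0,\infty].$$
\end{defn}

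The approximate relations now become exact.

\begin{lem}\label{lem:sigma}
For unimodular pairs the following hold.
\begin{enumerate}[$(1)$]
\item $\sigma(a+rb,b)=\sigma(a,b)$, and $\sigma(u,b)=0$ for $u\in R^\times$.
\item $\sigma(a,b)=\sigma(b,a)$.
\item $\sigma(aa',b)\leq\sigma(a,b)+\sigma(a',b)$.
\item If $aa'\equiv-1\pmod b$, then $\sigma(a,b)=\sigma(a',b)$.
\item $\tau_R(M(a,b))\leq\sigma(a,b)+c$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $(a+rb)^m\equiv a^m\pmod b$, item $(1)$ follows from Lemma~\ref{lem:men} $(1)$. Item $(3)$ follows from Lemma~\ref{lem:men} $(3)$ applied to $a^m$ and $a'^m$. In $(4)$, the product $M(a^m,b)M(a'^m,b)$ has norm at most $3c$, so the norms of the two factors differ by at most $3c$. Item $(5)$ follows from $\dist(M(a^m,b),M(a,b)^m)\leq cm$.

For $(2)$, observe that consecutive terms in the list
$$M(a^{m^2},b),\quad M(a^m,b)^m,\quad M(b,a^m)^m,\quad M(b^m,a^m)$$
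are at distance at most $cm$. The same holds with $a$ and $b$ interchanged, and $M(b^m,a^m)\approx M(a^m,b^m)$. Hence
$$\dist\bigl(M(a^{m^2},b),M(b^{m^2},a)\bigr)\leq6cm+c.$$
Divide by $m^2$ and pass to the limit; the squares are cofinal for divisibility.
\end{proof}

We call a polynomial \textit{monic} if its leading coefficient is a unit. The next proof is Suslin's induction \cite{Sus}, carried out for $\sigma$.

\begin{prop}\label{prop:monic}
Let $A$ be semilocal, and let $(f,g)$ be a unimodular pair in $A[t]$ with $f$ monic. Then $\sigma(f,g)=0$, and hence $\tau_{A[t]}(M(f,g))\leq c$.
\end{prop}
\begin{proof}
We use induction on $n=\deg f$. If $n=0$, then $f$ is a unit. Let $n\geq1$. By Lemma~\ref{lem:sigma} $(1)$ and $(2)$ we may assume $\deg g<n$. Choose $p,q$ with $fq-gp=1$ and $\deg p<n$. Comparing degrees shows that $\deg q<n$.

The pair $(g(0),q(0))$ is unimodular in the semilocal ring $A$. So there is $\lambda\in A$ such that $g(0)+\lambda q(0)$ is a unit. Put $f_1=f+\lambda p$ and $g_1=g+\lambda q$. Then $f_1q-g_1p=1$, and Lemma~\ref{lem:sigma} $(1)$, $(2)$, $(4)$ give
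$$\sigma(f,g)=\sigma(f,p)=\sigma(f_1,p)=\sigma(f_1,g_1).$$
Here $f_1$ is monic of degree $n$, $\deg g_1<n$, and $g_1(0)$ is a unit. Thus $f_1-f_1(0)g_1(0)^{-1}g_1=tf_2$ with $f_2$ monic of degree $n-1$. Therefore
$$\sigma(f_1,g_1)=\sigma(tf_2,g_1)\leq\sigma(t,g_1)+\sigma(f_2,g_1).$$
The first term equals $\sigma(g_1(0),t)=0$. The second vanishes by induction.
\end{proof}

\section{Bounded reduction of monic elements to $\SL_2$}\label{sec:red}
\subsection{Principal minors}
Let $\alpha_i$, $i\in I$, be the simple roots, $s_i$ the simple reflections, and $\omega_i$ the fundamental weights. Let $B^\pm$ be the standard opposite Borel subgroups, with unipotent radicals $U^\pm$. For $J\subseteq I$, let $G_J\leqslant G$ be the simply connected subgroup with simple roots $\alpha_j$, $j\in J$.

Let $v_i$ be a highest weight generator of the Weyl module of highest weight $\omega_i$ over $\Z$. Define $v_i'$ by $x_{-\alpha_i}(r)v_i=v_i+rv_i'$. Let $\Delta_i(g)$ and $\Delta_i'(g)$ be the $v_i$-coordinates of $gv_i$ and $gv_i'$. For $\SL_n$, the function $\Delta_i$ is the $i$-th leading principal minor. We recall four standard properties.

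\begin{enumerate}[(M1)]
\item The function $\Delta_i$ is invariant under $U^-$ on the left. On the right it is invariant under $U^+$, and under $x_{-\alpha_j}(r)$ for $j\neq i$. Moreover
\begin{gather*}
\Delta_i(gx_{-\alpha_i}(r))=\Delta_i(g)+r\Delta'_i(g),\qquad \Delta'_i(gx_{\alpha_i}(r))=\Delta'_i(g)+r\Delta_i(g),\\
\Delta_i'(g\,\alpha_j^\vee(u))=u^{-\langle\alpha_i,\alpha_j^\vee\rangle}\Delta_i'(g)\qquad(j\neq i).
\end{gather*}
\item Over a field, let $g\in B^-wB^+$. Then $\Delta_i(g)\neq0$ if and only if $w\omega_i=\omega_i$. If $w=s_i$, then $\Delta_i'(g)\neq0$.
\item Over a field, let $g\in B^-wB^+$, and let $w'$ be the shorter of $w$ and $ws_j$. Then $g$ or $gx_{-\alpha_j}(1)$ lies in $B^-w'B^+$.
\item (Chevalley--Matsumoto decomposition \cite{Mat}.) Over any ring $R$, if $\Delta_i(g)=1$, then $g\in U^-(R)\,G_{I\setminus\{i\}}(R)\,U^+(R)$. The functions $\Delta_l$, $l\neq i$, restrict to the principal minors of $G_{I\setminus\{i\}}$.
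\end{enumerate}

Items (M1) and (M2) are read off from the weights. For (M3), let $P_j=B^+\cup B^+s_jB^+$. The projective line $gP_j/B^+$ is a $B^-$-translate of $w'P_j/B^+$, so all but one of its points lie in $B^-w'B^+/B^+$. The two elements in (M3) give distinct points of this line. For (M4), the locus where $\Delta_i$ is invertible is the big cell of the $i$-th maximal parabolic subgroup, and $G_{I\setminus\{i\}}$ is the kernel of $\omega_i$ on its Levi factor.

\begin{defn}
An element $g\in G(A[t])$ is \textit{monic} if all $\Delta_i(g)$, $i\in I$, are monic polynomials.
\end{defn}

Any prescribed congruence can be realized without losing this property.

\begin{lem}\label{lem:lift}
Let $g\in G(A[t])$ and $F\in A[t]$ be monic. Let $\bar h$ be a product of $n$ root elements $x_{\pm\alpha_j}(\cdot)$ over $A[t]/(F)$, with all indices $j$ in a subset $J\subseteq I$. Then $\bar h$ has a lift $h$ such that $gh$ is monic, and $h$ is a product of at most $2n$ root elements $x_{\pm\alpha_j}(\cdot)$, $j\in J$. In particular, $\Delta_i(gh)=\Delta_i(g)$ for $i\notin J$.
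\end{lem}
\begin{proof}
It suffices to treat $n=1$. For $x_{\alpha_j}(\bar r)$ any lift of $\bar r$ works. For $x_{-\alpha_j}(\bar r)$, lift $\bar r$ to $r\in A[t]$ and put
$$h=x_{\alpha_j}(t^NF)\,x_{-\alpha_j}(r+t^NF).$$
By (M1), only the $j$-th principal minor changes. It becomes
$$\Delta_j(g)+(r+t^NF)\bigl(\Delta_j'(g)+t^NF\Delta_j(g)\bigr),$$
which is monic for large $N$.
\end{proof}

\subsection{The reduction}
In this subsection $A$ is semilocal. If $F$ is monic, then $A[t]/(F)$ is a finite $A$-module. So only finitely many maximal ideals of $A[t]$ contain $F$.

\begin{lem}\label{lem:gen}
Let $g\in G(A[t])$ be monic. Multiplying $g$ on the right by at most $2|I||\Phi^+|$ root elements, we can obtain a monic element $g'$ such that $(\Delta_i(g'),\Delta_i'(g'))$ is unimodular for every $i$.
\end{lem}
\begin{proof}
For a maximal ideal $\m$ of $A[t]$, define the Weyl group element $w_\m$ by $g\bmod\m\in B^-w_\m B^+$. Put $F=\prod_i\Delta_i(g)$. By (M2), $w_\m\neq1$ exactly for the finitely many $\m$ that contain $F$.

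Fix $j\in I$. By (M3) and the Chinese remainder theorem, there is $\bar r\in A[t]/(F)$ such that right multiplication by $x_{-\alpha_j}(\bar r)$ replaces each of these $w_\m$ by the shorter of $w_\m$ and $w_\m s_j$. Lift $x_{-\alpha_j}(\bar r)$ by Lemma~\ref{lem:lift}, and multiply $g$ by the lift. The new element is monic. The lift lies in $P_j$, so at every other maximal ideal the value $w_\m=1$ is replaced by $1$ or $s_j$. Call this a $j$-\textit{move}; it uses at most two root elements.

Perform the $j$-moves for all $j\in I$ in turn, recomputing $F$ each time, and call this a round. If $w_\m$ has length at most $1$, then this remains so. If $w_\m$ has length at least $2$, then it has a right descent, and it becomes strictly shorter during the round. After $|\Phi^+|$ rounds every $w_\m$ has length at most $1$. By (M2), no $\m$ then contains both $\Delta_i$ and $\Delta_i'$.
\end{proof}

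\begin{prop}\label{prop:local}
Suppose that $\Phi$ is not of type $C$. There is $c_1=c_1(\Phi)$ such that $\tau_{A[t]}(g)\leq c_1$ for every semilocal ring $A$ and every monic $g\in G(A[t])$.
\end{prop}
\begin{proof}
Below, ``bounded'' means bounded in terms of $\Phi$ alone. Let $J\subseteq I$ be a connected subdiagram that contains $\alpha_0$, with $|J|\geq2$. Let $i\in J$ be a vertex farthest from $\alpha_0$, and let $j$ be its neighbour in $J$. The long simple roots form a connected subdiagram, so $\alpha_j$ is at least as long as $\alpha_i$. Hence $\langle\alpha_i,\alpha_j^\vee\rangle=-1$.

We claim that every monic $g\in G_J(A[t])$ is at bounded distance from a monic element of $G_{J\setminus\{i\}}(A[t])$. By Lemma~\ref{lem:gen} for $G_J$, we may assume that $u=\Delta_i'(g)$ is a unit modulo $f=\Delta_i(g)$. Over $A[t]/(f)$, the element $\alpha_j^\vee(u^{-1})$ is a product of six root elements $x_{\pm\alpha_j}(\cdot)$. Multiply $g$ by a lift of it given by Lemma~\ref{lem:lift}. The result is monic, and by (M1) it has $\Delta_i=f$ and $\Delta_i'\equiv1\pmod f$.

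Right multiplication by a suitable $x_{\alpha_i}(r)$ now makes $\Delta_i'=1$. Further multiplication by $x_{-\alpha_i}(1-f)$ makes $\Delta_i=1$. The other principal minors do not change. The claim follows from (M4) and (M1), since elements of $U^\pm(A[t])$ have length at most $|\Phi^+|$.

Apply the claim repeatedly, starting from $J=I$. We find that $g$ is at bounded distance from a matrix with monic upper left entry in the copy of $\SL_2(A[t])$ attached to $\alpha_0$. Proposition~\ref{prop:monic} and \eqref{eq:tau} finish the proof.
\end{proof}

\section{Patching and sublinear length of powers}\label{sec:patch}
\subsection{Quillen patching with lengths}
\begin{lem}\label{lem:patch}
Let $A$ be a domain, and let $s_0,\ldots,s_r$ be nonzero elements that generate the unit ideal. Then for every $h\in\E(A[t])$,
$$|h(1)h(0)^{-1}|_A\leq L\sum_{i=0}^r|h|_{A_{s_i}[t]} .$$
\end{lem}
\begin{proof}
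Fix $s=s_i$, and write $h=\prod_{j=1}^nx_{\rho_j}(f_j(t))$ over $A_s[t]$, with $n=|h|_{A_s[t]}$. For variables $u,w$, write $f_j(u+w)-f_j(u)=wq_j(u,w)$. Put $g_j=\prod_{l<j}x_{\rho_l}(f_l(u))$. Then
$$h(u+w)h(u)^{-1}=\prod_{j=1}^ng_j\,x_{\rho_j}(wq_j(u,w))\,g_j^{-1}.$$
Specialize $\mathbf g$ to $g_j\in G(A_s[u])$ in Lemma~\ref{lem:dil}. The $p_l$ become polynomials $p_{jl}\in A_s[u][y,z]$. Choose $\nu$ such that all $s^\nu p_{jl}$ lie in $A[u][y,z]$.

Let $v$ be a new variable. For all large $N$, the polynomials $z_j=s^{N-3\nu}v\,q_j(u,s^Nv)$ lie in $A[u,v]$. Substituting $w=s^Nv$, $y=s^\nu$ and $z=z_j$ expresses the $j$-th factor above as a product of $L$ root elements over $A[u,v]$. Since $A\to A_s$ is injective, we get
$$|h(u+s^Nv)h(u)^{-1}|_{A[u,v]}\leq L\,|h|_{A_s[t]}\qquad\text{for all large }N.$$

Take one $N$ that works for all $s_i$, and write $1=\sum_is_i^Nb_i$ with $b_i\in A$. For each $i$, specialize $u$ to $\sum_{l<i}s_l^Nb_l$ and $v$ to $b_i$. The resulting elements telescope to $h(1)h(0)^{-1}$.
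\end{proof}

\subsection{Proof of Theorem~\ref{thm:sub}}
\begin{proof}
For $g\in\E(R)$ put $\lambda_R(g)=\lim_m|g^m|_R/m$; the limit exists by subadditivity. Every element of $\E(R)$ is the image of an element of $\E(A)$ for some $A=\Z[x_1,\ldots,x_k]$. Ring homomorphisms do not increase lengths. So it suffices to treat this ring $A$, a Noetherian domain of dimension $d=k+1$. We shall prove
\begin{equation}\label{eq:unif}
\lambda_A(g)\leq L^2(d+1)(c_1+1)\qquad\text{for all }g\in\E(A).
\end{equation}
Since $\lambda_A(g^m)=m\lambda_A(g)$, this forces $\lambda_A=0$.

\textbf{Step 1: a monic path.} The group $\E(A)$ is generated by the root subgroups of the roots $\pm\alpha_j$. Write $g=\prod_lx_{\rho_l}(a_l)$ with such roots $\rho_l$. Apply Lemma~\ref{lem:lift} to the identity element, to $F=t(t-1)$, and to $\bar h=\prod_lx_{\rho_l}(a_lt)$. We get a monic $h\in\E(A[t])$ with $h(0)=1$ and $h(1)=g$.

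\textbf{Step 2: local estimates.} Call a nonzero $s\in A$ \textit{good} if $\lambda_{A_s[t]}(h)\leq L(c_1+1)$. We claim that for any finite nonempty set of prime ideals there is a good element outside all of them.

Let $S$ be the complement of their union. The ring $A_S$ is semilocal, and $h$ is monic over $A_S[t]$. By Proposition~\ref{prop:local} and \eqref{eq:norms}, there is $m\geq1$ with $|h^m|_{A_S[t]}\leq L(c_1+1)m$. A word realizing this bound has finitely many denominators, so it is defined over $A_s[t]$ for some $s\in S$. This $s$ is good, by subadditivity.

\textbf{Step 3: a cover of bounded size.} Choose a good $s_0$. Suppose $s_0,\ldots,s_{i-1}$ are chosen and generate a proper ideal. Choose a good $s_i$ outside all minimal primes of that ideal. By induction, every prime that contains $s_0,\ldots,s_i$ has height at least $i+1$. So for some $r\leq d$, the elements $s_0,\ldots,s_r$ generate the unit ideal.

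Lemma~\ref{lem:patch}, applied to $h^m$, now gives
$$|g^m|_A\leq L\sum_{i=0}^r|h^m|_{A_{s_i}[t]}.$$
Dividing by $m$ and letting $m\to\infty$ proves \eqref{eq:unif}.
\end{proof}

\section{Property $\TT$ and actions on hyperbolic spaces}\label{sec:hyp}
\subsection{Vanishing of quasi-homomorphisms}
\begin{prop}\label{prop:TT}
Suppose that $\Phi$ is not of type $C$, and let $\Gamma$ have finite index in $\E(R)$. Then $Q(\Gamma)=0$. If $R$ is finitely generated, then $\Gamma$ has $\TT$.
\end{prop}
\begin{proof}
For every root $\alpha$ there is a root $\beta$ with $\langle\alpha,\beta^\vee\rangle=\pm1$. If $\alpha$ is long, take $\beta$ in an $A_2$ subsystem containing $\alpha$. If $\alpha$ is short, take any root that is neither proportional nor orthogonal to $\alpha$. Then $\beta^\vee(-1)\in\E(R)$ conjugates $x_\alpha(r)$ to its inverse. So every $\phi\in Q(\E(R))$ vanishes on root elements. If $D$ is the defect of $\phi$, then $m|\phi(g)|\leq D|g^m|_R$ for all $m$. By Theorem~\ref{thm:sub}, $Q(\E(R))=0$.

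Let $R$ be finitely generated, and let $b$ be a quasi-cocycle on $\E(R)$ of defect $D$. Write $b=b_0+b_1$, where $b_0$ takes values in the invariant vectors and $b_1$ in their orthogonal complement. By Theorem~\ref{thm:mim} $(i)$, $b_1$ is bounded. For each unit vector $\xi$, the function $\operatorname{Re}\langle b_0(\cdot),\xi\rangle$ is a quasi-homomorphism of defect at most $D$. Its homogenization is zero, so it is bounded by $D$. Hence $\|b_0\|\leq D$. Thus $\E(R)$ has $\TT$, and so does $\Gamma$. In particular $Q(\Gamma)=0$.

For general $R$, each element of $\Gamma$ lies in $\Gamma\cap\E(R_0)$ for some finitely generated subring $R_0$. So $Q(\Gamma)=0$ again.
\end{proof}

\subsection{No actions of general type}
Here $\Phi$ is arbitrary. Following a boundary point from one root subgroup to the next is an idea used by Karlsson--Noskov and Manning; see \cite{Man}. We add what is needed for finite index subgroups and general rings.

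We need one remark on \eqref{eq:comm}:
\begin{itemize}
\item[$(*)$] Each root $\beta$ can be written as $\gamma+j_0\varepsilon$, with $\gamma,\varepsilon$ linearly independent roots and $j_0\in\{1,2\}$, so that $N_{1j_0}=\pm1$ and at most one factor in \eqref{eq:comm} has $i>1$.
\end{itemize}
This is checked in rank $2$. In $A_2$, and for long roots of $G_2$, write $\beta$ as a sum of two roots of its own length. In $B_2$, and for short roots of $G_2$, take a suitable base with $\gamma$ long and $\varepsilon$ short.

\begin{prop}\label{prop:ngt}
No finite index subgroup $\Gamma$ of $\E(R)$ has an action of general type on a hyperbolic space.
\end{prop}
\begin{proof}
Suppose there is such an action, and fix a base point $o$. By (H1), we may assume that $R$ is finitely generated and that $\Gamma$ is normal in $\E(R)$. Call $T\subseteq\Gamma$ \textit{bounded} if $To$ is bounded. Finite products and finite unions of bounded sets are bounded.

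The set $M_\beta=\{a\in R:x_\beta(a)\in\Gamma\}$ is an additive subgroup of finite index. Put $V_\beta=x_\beta(M_\beta)$. For $g\in\E(R)$, let
$$\Omega(g)=\{\beta\in\Phi:gV_\beta g^{-1}\text{ is unbounded}\}.$$

\textbf{Step 1: if $\beta\in\Omega(g)$, then $\Omega(g)$ contains a root other than $\pm\beta$.} Twisting the action by $g$, we may take $g=1$. Suppose that $V_\rho$ is bounded for all $\rho\neq\pm\beta$. Choose $\gamma,\varepsilon,j_0$ as in $(*)$.

Since $R$ is Noetherian, the ideal $M_\varepsilon R$ is generated by some $b_1,\ldots,b_r\in M_\varepsilon$. This ideal has finite index, and so do its powers. Hence the ideal $\mathfrak a=(b_1^{j_0},\ldots,b_r^{j_0})$ has finite index.

Fix $l$ and put $b=b_l$ in \eqref{eq:comm}. The factors with $i=1$ are additive in $a$. So they all lie in $\Gamma$ when $a$ belongs to a suitable finite index subgroup $M_l$ of $M_\gamma$. For such $a$, the commutator lies in the bounded set $V_\gamma V_\varepsilon V_\gamma V_\varepsilon$. The factor with $i>1$, if there is one, must then lie in $\Gamma$ too. So every factor except $x_\beta(\pm ab_l^{j_0})$ lies in some $V_\rho$ with $\rho\neq\pm\beta$.

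It follows that $x_\beta(b_l^{j_0}M_l)$ is a bounded subgroup of $V_\beta$. The sum $\sum_lb_l^{j_0}M_l$ has finite index in $\mathfrak a$, and hence in $R$. Thus $V_\beta$ is bounded, a contradiction.

\textbf{Step 2: $\Omega(g)$ is empty for every $g$.} Let $\Psi$ be any system of positive roots, and let $U\leqslant\E(R)$ be its unipotent group. We first note that $g(U\cap\Gamma)g^{-1}$ is bounded if $\Omega(g)\cap\Psi=\emptyset$. Indeed, order $\Psi=\{\rho_1,\rho_2,\ldots\}$ by height, and let $U_l$ be generated by the root subgroups of $\rho_l,\rho_{l+1},\ldots$. Then $U_l/U_{l+1}\cong R$, so
$$U_l\cap\Gamma=F_l\,V_{\rho_l}\,(U_{l+1}\cap\Gamma)$$
for a finite set $F_l\subseteq\Gamma$. The assertion follows by descending induction on $l$.

Now suppose $\Omega(g)\neq\emptyset$. Any two roots that are not opposite lie in a common positive system. By (H4) and Step 1, the limit set of $gV_\beta g^{-1}$ is the same for all $\beta\in\Omega(g)$. Call it $\Lambda_g$; it has one or two points.

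Let $x=x_\gamma(a)$ be any root element. By Step 1 there is $\beta\in\Omega(g)$ with $\beta\neq-\gamma$. Choose $\Psi$ containing $\beta$ and $\gamma$. Then $x\in U$, so
$$(gx)(U\cap\Gamma)(gx)^{-1}=g(U\cap\Gamma)g^{-1}.$$
This nilpotent group is unbounded. Hence $\Omega(gx)$ meets $\Psi$, and $\Lambda_{gx}=\Lambda_g$ by (H4).

Since root elements generate $\E(R)$, the set $\Lambda_g$ is defined for all $g$ and does not depend on $g$. But $\Lambda_{\delta g}=\delta\Lambda_g$ for $\delta\in\Gamma$. So $\Gamma$ has a finite orbit on the boundary, contrary to (H1).

\textbf{Step 3: conclusion.} There is a finite set $F\subseteq\E(R)$ such that every root element has the form $vf$ with $v\in\bigcup_\beta V_\beta$ and $f\in F$. We have
$$v_1f_1\cdots v_nf_n=\Bigl(\prod_{l=1}^n(f_1\cdots f_{l-1})\,v_l\,(f_1\cdots f_{l-1})^{-1}\Bigr)f_1\cdots f_n .$$
Together with Step 2, this shows that $\{\delta\in\Gamma:|\delta|_R\leq n\}$ is bounded for each $n$. By \eqref{eq:norms}, every conjugacy class of $\Gamma$ is therefore bounded. In other words, each $\delta\in\Gamma$ moves all points of $\Gamma o$ by a bounded amount. So $\Gamma$ fixes its limit set pointwise, again contrary to (H1).
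\end{proof}

\subsection{Proofs of Theorem~\ref{mthm:A} and its corollaries}
\begin{proof}[Proof of Theorem~$\ref{mthm:A}$]
By Propositions~\ref{prop:TT} and~\ref{prop:ngt}, it remains to exclude loxodromic elements in $(ii)$. An action that has one, and is not of general type, is lineal or focal. So a subgroup $\Gamma_0$ of index at most $2$ fixes a boundary point. By (H2), $Q(\Gamma_0)\neq0$. This contradicts Proposition~\ref{prop:TT}.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor:hom}$]
The preimage of $\Lambda_0$ has finite index in $\Gamma$. By Theorem~\ref{mthm:A}, its image is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor:H2}$]
For $n\geq5$, the Steinberg group $\St_n(R)$ is a central extension of $\E_n(R)$ \cite{vdK77}, and all central extensions of $\St_n(R)$ split \cite[\S5]{Mil}. Bounded cohomology is unchanged by amenable kernels, so $H^2_{\mathrm b}(\E_n(R);\R)\cong H^2_{\mathrm b}(\St_n(R);\R)$. Since $H^2(\St_n(R);\R)=0$, it suffices to show that $Q(\St_n(R))=0$.

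Each element of $\St_n(R)$ comes from $\St_n(A)$ for some $A=\Z[x_1,\ldots,x_k]$. By Tulenbaev's stability theorem \cite{Tul}, for $n\geq5$ the kernel of $\St_n(A)\to\E_n(A)$ is $K_2(A)$. This group equals $K_2(\Z)=\Z/2\Z$. So homogeneous quasi-homomorphisms on $\St_n(A)$ descend to $\E_n(A)$, where they vanish.
\end{proof}

\section{Symplectic and noncommutative universal lattices}\label{sec:sharp}
We prove Theorem~\ref{mthm:B}. By (H3), and since $Q$ injects under restriction to finite index subgroups, it is enough to show that $Q$ is infinite dimensional for the two ambient groups.

\subsection{The symplectic case}
The universal cover of $\Sp_{2n}(\R)$ carries the Maslov quasi-homomorphism $\mu$ \cite{BaGh}. It is homogeneous, and on the preimage of $\mathrm U(n)$ it is the argument of the complex determinant.

For $g\in\Sp_{2n}(\Z[x_1,\ldots,x_k])$, let $g(s)\in\Sp_{2n}(\R)$ be its value at $(s,0,\ldots,0)$. Choose a continuous lift $\tilde g(s)$ to the universal cover. For $0<b<1$ put
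$$\mu_b(g)=\mu(\tilde g(b))-\mu(\tilde g(0)).$$
Two lifts differ by a constant central element, so $\mu_b$ is well defined. A product of lifts is a lift of the product. Hence $\mu_b$ is a homogeneous quasi-homomorphism.

Consider $g_j=\left(\begin{smallmatrix}x_1^j&-1\\1&0\end{smallmatrix}\right)$ in $\Sp_2\leqslant\Sp_{2n}$, for $j\geq 1$. For $s\in[0,1]$, the matrix $g_j(s)$ is conjugate in $\SL_2(\R)$ to the rotation by $\pm\arccos(s^j/2)$. The conjugating matrix can be chosen continuously in $s$. As $\mu$ is invariant under conjugation,
$$\mu_b(g_j)=\pm\arcsin(b^j/2),$$
with a sign that does not depend on $b$. In a nontrivial linear combination of the $\mu_b$ evaluated at $g_j$, the term with the largest $b$ dominates as $j\to\infty$. So the $\mu_b$ are linearly independent. \qed

\begin{rem}\label{rem:real}
The function $\mu$ vanishes on the one-parameter subgroups that lift the real root subgroups, because $x_\alpha(r)$ is conjugate to $x_\alpha(2r)$ under the real torus. So each $\mu_b$ vanishes on root elements. Thus Theorem~\ref{thm:sub} is false in type $C$, and $\Sp_{2n}(\Z[x])$ is not boundedly generated by root elements.

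More generally, $Q(\E(C_n,R))\neq0$ whenever $R$ is finitely generated and $\mathrm{Hom}(R,\R)$ is infinite. Indeed, this real algebraic set then contains a path along which some $r\in R$ is not constant. Shorten the path and add an integer to $r$, so that $r$ takes values in $(-2,2)$ and has different values at the two ends. Then use $r$ in place of $x_1^j$.
\end{rem}

\subsection{The noncommutative case}
We use a variant of the Dieudonn\'e determinant. Related estimates for commutator lengths over skew fields are due to Gvozdevsky \cite{Gvo}.

\begin{lem}\label{lem:dieu}
Let $K$ be a skew field and $N\geq 2$. There is a linear map $q\mapsto\hat q$ from $Q(K^\times)$ to $Q(\mathrm{GL}_N(K))$ such that $\hat q(\diag(a,1,\ldots,1))=q(a)$.
\end{lem}
\begin{proof}
Let $D$ be the defect of $q$, and let $U$ be the upper unitriangular group. By the Bruhat decomposition, each $g$ lies in $U\nu U$ for a unique monomial matrix $\nu$. Let $f(g)$ be the sum of the values of $q$ on the nonzero entries of $\nu$. Then $f$ is $U$-invariant on both sides. For diagonal $h$ we have $|f(gh)-f(g)-f(h)|\leq ND$.

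Let $s$ be the permutation matrix of $(i,i+1)$. We claim that $|f(gs)-f(g)|\leq2D$. Write $g=u\nu E_{i,i+1}(a)u'$, where $u,u'\in U$, $su's\in U$, and $E_{i,i+1}(a)$ is an elementary matrix. If $\nu E_{i,i+1}(a)\nu^{-1}\in U$, then the monomial part of $gs$ is $\nu s$, and $f(gs)=f(g)$. Otherwise $a\neq0$ and $\nu E_{i+1,i}(a^{-1})\nu^{-1}\in U$. In the coordinates $i,i+1$ we have
$$\begin{pmatrix}1&a\\0&1\end{pmatrix}\begin{pmatrix}0&1\\1&0\end{pmatrix}=\begin{pmatrix}1&0\\a^{-1}&1\end{pmatrix}\begin{pmatrix}a&0\\0&-a^{-1}\end{pmatrix}\begin{pmatrix}1&a^{-1}\\0&1\end{pmatrix}.$$
So the monomial part of $gs$ is obtained from $\nu$ by multiplying two entries by $a$ and $-a^{-1}$. Since $q(a)+q(-a^{-1})=0$, the claim follows.

Any $g'$ has the form $uhwu'$, with $u,u'\in U$, $h$ diagonal, and $w$ a product of at most $N(N-1)/2$ such matrices $s$. Moreover $f(g')=f(h)$. Hence $|f(gg')-f(g)-f(g')|\leq N^2D$. Let $\hat q$ be the homogenization of $f$.
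\end{proof}

Let $F_2=\langle a,b\rangle$ carry a bi-invariant order, and let $K\supseteq\Z[F_2]$ be the Malcev--Neumann skew field of series with well-ordered support. The least element of the support defines a homomorphism $K^\times\to F_2$, which is the identity on $F_2$. So every $q\in Q(F_2)$ extends to $K^\times$.

The ring $\mathrm M_3(\Z[F_2])$ is generated by
$$X=\begin{pmatrix}0&1&0\\0&0&1\\0&0&0\end{pmatrix}\quad\text{and}\quad Y=\begin{pmatrix}0&a&a^{-1}\\0&b&b^{-1}\\1&0&0\end{pmatrix}.$$
Indeed, $X^2Y=e_{11}$ and $Ye_{11}=e_{31}$. Multiplying by $X$ gives all matrix units, and these isolate the entries of $Y$. For $k\geq 2$ we therefore get a homomorphism
$$\E_n(\Z\langle x_1,\ldots,x_k\rangle)\twoheadrightarrow\E_n(\mathrm M_3(\Z[F_2]))\leqslant\mathrm{GL}_{3n}(K).$$
By the Whitehead lemma, its image contains $\diag(w,1,\ldots,1)$ for every $w\in[F_2,F_2]$.

Lemma~\ref{lem:dieu} now gives a linear map $Q(F_2)\to Q(\E_n(\Z\langle x_1,\ldots,x_k\rangle))$. An element of its kernel vanishes on $[F_2,F_2]$, so it is a homomorphism by Bavard's formula for the defect \cite[Chapter 2]{Cal}. Thus the kernel has dimension at most $2$. Since $Q(F_2)$ is infinite dimensional, Theorem~\ref{mthm:B} follows. \qed

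\bigskip
Our results decide property $\TT$ for all finitely generated rings outside type $C$, and for polynomial rings over $\Z$ with at least one variable in type $C$. In type $C$ we have not been able to prove the converse of Remark~\ref{rem:real}.

\begin{que}
Let $R$ be finitely generated with $\mathrm{Hom}(R,\R)$ finite. Does $\E(C_n,R)$, $n\geq2$, have property $\TT$?
\end{que}

\end{document}
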